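\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{assn}[thm]{Assumption}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\bt}{\mathbf{t}}

\title{The mountain climbing problem for many climbers\\ on random mountains.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider $N$ climbers who must ascend $N$ mountains of equal height while keeping a common altitude. If each mountain has $n$ monotone pieces, they may need $n^N$ moves. In this paper, we determine how many moves they need on independent random walk mountains of height $L$, for which $n$ is of order $L^2$. The answer is of order $L^{\lambda_N}$, where $\lambda_N=(1+\sqrt{1+8N})/2$, for every centred step density with exponential tails. For Laplace steps we obtain the mean exactly, as well as a limit law. We also prove that, for independent Brownian motions, every non-trivial continuum contained in $\{B_1(t_1)=\dots=B_N(t_N)\}$ has Hausdorff dimension $\lambda_N/2$.
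\end{abstract}

\section{Introduction and main results}

The mountain climbing problem asks whether several climbers, each on the profile of a different mountain, can go from sea level to summits of the same height while remaining at equal altitudes. It goes back to Homma \cite{Ho} and to Sikorski and Zarankiewicz \cite{SZ}, and it was taken up by Whittaker \cite{Wh} and Keleti \cite{Ke}, among others. The answer is positive when the profiles have no plateaux. However, a dip in one mountain forces all the other climbers to retrace their steps, and these retreats interfere with one another. The length of the solution is therefore a separate question. Goodman, Pach and Yap \cite{GPY} studied the problem for two climbers in connection with motion planning. For $N$ mountains with $n$ monotone pieces each, the worst case is $n^N$ moves (see Section~\ref{worst}).

Random mountains have been considered for two climbers, whose route is a level line of the function $f_1(s)-f_2(t)$. Dalang and Mountford \cite{DM1} constructed Jordan curves in the level sets of additive Brownian motion. Pete \cite{Pe} met the discrete problem in his study of corner percolation, whose contours are traced by two climbers on simple random walk mountains. He proved that the mean length of a contour of diameter $n$ is $n^{\delta+o(1)}$, with $\delta=(1+\sqrt{17})/4$. He also conjectured that $\delta$ is the dimension of the curves in \cite{DM1}, a question which is recorded as open in \cite{DM2}. His computation rests on a planar description of all the contours at a given level, and leads to a singular differential equation of order six. For three or more climbers we know of no result, and of no conjecture for the exponent.

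Our aim is to settle the question for any number of climbers. We reveal the dips of the mountains from the deepest to the shallowest, and follow the resulting subdivision of the route into cells. For a single path this is the decomposition of Neveu and Pitman \cite{NP}; read backwards, it is the renormalisation of Le Doussal, Monthus and Fisher \cite{LMF}. It turns out that the mean number of cells and their mean total height obey a linear system of order two, whose leading eigenvalue is the exponent we seek. As is usual for fragmentations and random recursive constructions \cite{Be,MW}, the eigenvector gives an additive martingale. The standard theory does not apply to it, because the cells are far from independent: one dip splits many cells at the same time. Our main estimate shows that pairs of cells which share a piece of mountain are rare, the gain being given by the difference between the exponents for $N$ and for $N-1$ climbers.

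We now fix some terminology. A \emph{crossing} of $[b,c]$ is a continuous function on a compact interval which equals $b$ at one endpoint (the \emph{foot}), equals $c$ at the other (the \emph{summit}), and lies in $(b,c)$ in between. Its \emph{height} is $c-b$. Given crossings $f_1,\dots,f_N$ of the same interval, the product $C$ of their domains is called a \emph{box}, and the $f_i$ are its \emph{sides}. We put
\[
M(C)=\{\bt\in C: f_1(t_1)=\dots=f_N(t_N)\},
\]
and denote the common value by $h(\bt)$. Exactly one point of $M(C)$ has altitude $b$ and exactly one has altitude $c$. They are the foot and the summit of $C$, or its \emph{corners}. An \emph{ascent} is a continuous path in $M(C)$ from the foot to the summit.

For all the mountains considered below, almost surely, every ascent has the same image. This image is an arc $\Gamma(C)$, which we call the \emph{route} (Lemma~\ref{route}). A \emph{move} is a maximal subarc of the route along which $h$ is monotone. The exponents are
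\[
\lambda_k=\frac{1+\sqrt{1+8k}}{2},\qquad\text{so that}\qquad \lambda_k^2=\lambda_k+2k,\qquad k\ge0 .
\]

Our discrete mountains are built from a step density $p$ with the following property.

\begin{assn}\label{steps}
The probability density $p$ has mean zero, and $p(x)\le Ce^{-c|x|}$ for some $c,C>0$ and all $x\in\mathbb{R}$.
\end{assn}

A \emph{random walk mountain of height $L$} is the walk conditioned to go from $0$ to $L$ inside $(0,L)$. More precisely, it is the linear interpolation of a sequence $0=x_0,x_1,\dots,x_k=L$ of any length $k\ge1$, with law proportional to
\begin{equation}\label{weight}
\prod_{j=1}^{k}p(x_j-x_{j-1})\prod_{j=1}^{k-1}\mathbf{1}_{\{0<x_j<L\}}\,\dd x_j .
\end{equation}
The total mass of \eqref{weight} is finite, and it is positive for large $L$ (Lemma~\ref{renewal}). Our first main result gives the order of the number of moves.

\begin{thm}\label{thm:walk}
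Let $N\ge1$ and $\lambda=\lambda_N$. Suppose that Assumption~\ref{steps} holds, and let $\NN_L$ be the number of moves of $N$ climbers on independent random walk mountains of height $L$.
\begin{enumerate}
\item[(i)] There are constants $c,C>0$ such that $cL^{\lambda}\le\E[\NN_L]\le CL^{\lambda}$ for all large $L$. Moreover,
\[
\lim_{K\to\infty}\liminf_{L\to\infty}\PP\big(K^{-1}L^{\lambda}\le\NN_L\le KL^{\lambda}\big)=1 .
\]
\item[(ii)] If $p(x)=\frac12e^{-|x|}$, then for every $L>0$,
\[
\E[\NN_L]=\frac{(\lambda-1)(1+L/2)^{\lambda}+\lambda\,(1+L/2)^{1-\lambda}}{2\lambda-1},
\]
and $\NN_L/\E[\NN_L]$ converges in law to a strictly positive random variable with mean one and finite variance.
\end{enumerate}
\end{thm}

We do not prove convergence in law for general steps. Our second main result describes the geometry in the Brownian case. A \emph{Brownian crossing} of $[b,c]$ is the piece of a Brownian motion started at $b$ between its last visit to $b$ before hitting $c$, and that hitting time. A \emph{continuum} is a compact connected set with more than one point.

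\begin{thm}\label{thm:bm}
Let $N\ge2$ and $d_N=\lambda_N/2=(1+\sqrt{1+8N})/4$. The following statements hold almost surely.
\begin{enumerate}
\item[(i)] For $N$ independent Brownian crossings of $[0,1]$, every subarc of the route has Hausdorff and Minkowski dimension $d_N$. There is an injective ascent which is H\"older continuous of every order less than $1/d_N$, and no ascent is H\"older continuous of an order greater than $1/d_N$.
\item[(ii)] Let $B_1,\dots,B_N$ be independent linear Brownian motions with arbitrary fixed starting points, and let
\[
M=\{\bt\in(0,\infty)^N: B_1(t_1)=\dots=B_N(t_N)\}.
\]
Then $M$ contains continua. Each of them has Hausdorff and packing dimension $d_N$, and so does their union.
\end{enumerate}
\end{thm}

The rest of the paper is arranged as follows. Section 2 illustrates the theorems with some examples. In Section 3 we construct the route, describe the law of its subdivision and prove the moment estimates. The proofs of the main results are given in Section 4.

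\section{Examples}

In this section we spell out some particular cases and compare the typical behaviour with the worst one.

\subsection{Few climbers}

For $N=1$ the moves are the monotone pieces of the mountain, and $\lambda_1=2$. A random walk mountain thus has a number $n$ of pieces of order $L^2$, and Theorem~\ref{thm:walk} says that $N$ climbers need about $n^{d_N}$ moves.

For $N=2$ we find Pete's exponent $d_2=(1+\sqrt{17})/4$. Theorem~\ref{thm:bm}(ii), applied in each of the four open quadrants, shows that the Jordan curves of \cite{DM1} have this dimension, as predicted in \cite{Pe}. The axes play no role, since $d_2>1$.

The exponent $\lambda_N$ is an integer precisely when $N=k(k+1)/2$, and then it equals $k+1$. For three climbers and Laplace steps,
\[
\E[\NN_L]=\tfrac25(1+L/2)^3+\tfrac35(1+L/2)^{-2}.
\]
The Brownian route has dimension $3/2$ for three climbers, $2$ for six and $5/2$ for ten.

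\subsection{The worst case}\label{worst}

By Lemmas~\ref{rule} and \ref{route} below, distinct moves use distinct $N$-tuples of monotone pieces. Hence generic mountains with $n$ pieces need at most $n^N$ moves. This bound is attained for every odd $n$. Take crossings of $[0,1]$ such that the $i$-th one has all its interior minima very near $i/(3N)$ and all its interior maxima very near $1-i/(3N)$. Then each move of the first $i-1$ climbers passes through all the dips of the $i$-th mountain, and is cut into $n$ moves. So the worst-case exponent is $N$, whereas the typical exponent $d_N$ is asymptotic to $\sqrt{N/2}$.

\subsection{Multiple times of one Brownian motion}

Let $B$ be a linear Brownian motion, and consider the set of $N$-tuples of distinct positive times such that $B(t_1)=\dots=B(t_N)$. It has dimension $(N+1)/2$; see Rosen \cite{Ro}. The joint law of the restrictions of $B$ to $N$ disjoint compact intervals of $(0,\infty)$ is absolutely continuous with respect to the law obtained from independent Brownian motions. Each point of a continuum of multiple times lies in a subcontinuum contained in a product of such intervals with rational endpoints. Therefore every continuum of $N$-multiple times has dimension $d_N$, and so does the union of all of them. Note that $d_N<(N+1)/2$ for every $N\ge2$.

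\section{Some properties of routes and their cells}

From now on $\lambda=\lambda_N$. In estimates, $c$ and $C$ denote positive constants which may change from line to line.

\subsection{Construction of the route}

We call a family of crossings \emph{generic} if it has the following three properties:
\begin{itemize}
\item no crossing is constant on an interval;
\item the values at the interior local extrema are pairwise distinct over the whole family;
\item the differences between a local maximum and a local minimum of one crossing are pairwise distinct over the whole family.
\end{itemize}
Independent Brownian crossings and independent random walk mountains are almost surely generic. Indeed, the extrema of Brownian motion over disjoint compact intervals of $(0,\infty)$ have a joint density, and so do the interior vertices in \eqref{weight}. In this subsection we fix a box $C$ of height $L$ with generic sides, which are either all piecewise linear or all nowhere monotone.

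We always order the domain of a crossing from the foot to the summit. The \emph{depth} of a crossing $f$ of $[b,c]$ is
\[
D(f)=\max_{s\le s'}\big(f(s)-f(s')\big)<c-b .
\]
If $D(f)>0$, the maximum is attained at a unique pair $s<s'$. Put $a=f(s)$ and $z=f(s')$, and call $[z,a]$ the \emph{dip} of $f$. Cutting at $s$ and $s'$ \emph{splits} $f$ into crossings of $[b,a]$, $[z,a]$ and $[z,c]$, each of depth less than $D(f)$.

Let $0<m\le L$. Starting from $f_1,\dots,f_N$, we split the deepest piece as long as its depth is at least $m$. The resulting pieces are the \emph{slopes at scale $m$}. They have depth less than $m$ and height at least $m$, and so there are finitely many of them.

Boxes are split in a similar way. Suppose that the deepest side is $f_1$, with $s,s',z,a$ as above. For $j\ge2$, let $\tau_j$ be the first visit of $f_j$ to $a$ and let $\rho_j$ be its last visit to $z$. Then $\rho_j<\tau_j$, because $D(f_j)<a-z$. The \emph{children} of $C$ are
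\begin{align*}
C_1&=\{\bt\in C: t_1\le s,\ t_j\le\tau_j\text{ for }j\ge2\},\\
C_2&=\{\bt\in C: s\le t_1\le s',\ \rho_j\le t_j\le\tau_j\text{ for }j\ge2\},\\
C_3&=\{\bt\in C: t_1\ge s',\ t_j\ge\rho_j\text{ for }j\ge2\}.
\end{align*}
They are boxes over $[b,a]$, $[z,a]$ and $[z,c]$. We repeat this for every box with a side of depth at least $m$, and call the resulting boxes the \emph{cells at scale $m$}. We write $H(\sigma)$ for the altitude range of a cell $\sigma$. Its length $|H(\sigma)|$ is at least $m$.

The first lemma explains how the slopes drive the cells.

\begin{lem}\label{rule}
Each side of a cell at scale $m$ lies in a slope at scale $m$, which we say the cell \emph{uses}. Distinct cells use distinct $N$-tuples of slopes. Cells are split only at scales where a slope is split. When a slope $I$ with dip $[z,a]$ is split, a cell $\sigma$ is split if and only if it uses $I$ and $[z,a]\subset H(\sigma)$. In that case its children use the three new slopes, one each, and keep the other slopes of $\sigma$.
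\end{lem}

\begin{proof}
We argue by induction on the successive splits of slopes. Suppose that $I$, of range $[b,c]$, is split at scale $m$, and that $\sigma$ uses $I$. Write $H(\sigma)=[b',c']$. Since $c'-b'>m=D(I)$, the slope $I$ contains exactly one crossing of $[b',c']$. It runs from the last visit to $b'$ to the first visit to $c'$, and it is the side of $\sigma$. In particular, the depth of a side never exceeds that of its slope. Thus $\sigma$ is split at scale $m$ if and only if its side contains $s$ and $s'$.

The latter condition implies $[z,a]\subset[b',c']$. Conversely, if this inclusion holds then $b'<z<a<c'$, by genericity. The path stays at or below $a$ up to $s'$, and at or above $z$ from $s$ on, so the side contains $[s,s']$.

If the inclusion fails, then either $c'<a$ or $b'>z$. Accordingly, the first or the third new slope contains a crossing of $[b',c']$. By uniqueness, this crossing is the side of $\sigma$. The remaining assertions follow from the definition of the children.
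\end{proof}

\begin{lem}\label{route}
The set
\[
\Gamma(C)=\bigcap_{0<m\le L}\ \bigcup_{\sigma\text{ at scale }m}M(\sigma)
\]
is an arc joining the corners of $C$. It contains every connected subset of $M(C)$ which contains a corner. In the piecewise linear case, the number of moves equals the number of cells at all sufficiently small scales.
\end{lem}

\begin{proof}
The sets $M(C_1)$ and $M(C_2)$ meet only at their common summit, $M(C_2)$ and $M(C_3)$ meet only at their common foot, and $M(C_1)\cap M(C_3)=\emptyset$. The foot of $C$ belongs only to $C_1$, and its summit only to $C_3$. By induction, the sets $M(\sigma)$ at any scale form a chain: consecutive ones meet in a common foot or a common summit, and the others are disjoint.

In the piecewise linear case the splitting stops when all sides are monotone. Each $M(\sigma)$ is then an arc on which $h$ is monotone, and $h$ changes direction at each junction.

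In the nowhere monotone case every cell is eventually split. The largest diameter of a cell tends to zero, since otherwise some $f_i$ would be monotone on an interval. Assign $[0,1]$ to $C$, and assign the three thirds of the interval of a cell to its children, in the order of the chain. Sending nested intervals to nested cells defines a continuous bijection from $[0,1]$ onto $\Gamma(C)$.

Now let $K\subset M(C)$ be connected and contain a corner. By genericity, $a$ and $z$ are not extremal values of $f_j$ for $j\ge2$. Hence there are $\tau_j'>\tau_j$ and $\rho_j'<\rho_j$, arbitrarily close to $\tau_j$ and $\rho_j$, with $f_j(\tau_j')>a$ and $f_j(\rho'_j)<z$. Let $U$ be the set of $\bt\in M(C)$ such that, for all $j\ge2$,
\begin{equation}\label{clopen}
t_1<s'\ \Rightarrow\ t_j\le\tau_j',\qquad\qquad t_1>s\ \Rightarrow\ t_j\ge\rho_j' .
\end{equation}
This set is closed and contains both corners.

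If $t_1\le s'$ then $h(\bt)\le a$, so $t_j\neq\tau_j'$. If $t_1=s'$ then $h(\bt)=z$, so $t_j\le\rho_j<\tau'_j$. On $M(C)$, the first condition in \eqref{clopen} is therefore equivalent to the open condition $t_1\le s'\Rightarrow t_j<\tau_j'$. The second one is treated symmetrically. Thus $U$ is also open in $M(C)$, and $K\subset U$. Letting $\tau_j'\downarrow\tau_j$ and $\rho_j'\uparrow\rho_j$, we get $K\subset M(C_1)\cup M(C_2)\cup M(C_3)$.

These three sets are joined only at corners. So each non-empty set $K\cap M(C_k)$ contains a corner of $C_k$. It is also connected, being the image of $K$ under the map which collapses the other two sets to the adjacent corners. Iterating, we obtain $K\subset\Gamma(C)$.
\end{proof}

\subsection{The law of the splits}

We take independent Brownian crossings of $[0,L]$, or independent random walk mountains of height $L$, and use the logarithmic time $u=\log(L/m)$. Let $\F_u$ be generated by the splits made up to time $u$, that is, by the labels of the slopes which were split and by their dips.

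Denote by $Z(\ell)$ the total mass of \eqref{weight} with $L=\ell$, and by $Z_m(\ell)$ the mass of the paths of depth less than $m$. Then $Z_m(\ell)=Z(\ell)$ for $\ell\le m$. A descending slope, read from foot to summit, has steps with density $\check p(x)=p(-x)$. Quantities attached to $\check p$ carry a check.

\begin{lem}\label{branch}
Given $\F_u$, the slopes at scale $m$ are independent. Each is a Brownian crossing, or a random walk mountain for $p$ or $\check p$, over its range, conditioned to have depth less than $m$. A slope of range $[b,c]$ is split with dip $[a-m,a]$ at rate
\begin{equation}\label{rate}
\frac{\theta}{m}\,\mathbf{1}_{\{b+m<a<c\}}\,\dd a\,\dd u .
\end{equation}
In the Brownian case $\theta=1$. For an ascending random walk slope,
\begin{equation}\label{theta}
\theta=m^2\,\frac{Z_m(a-b)\,\check Z(m)\,Z_m(c-a+m)}{Z_m(c-b)},
\end{equation}
and for a descending one $p$ and $\check p$ are interchanged.
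\end{lem}

\begin{proof}
By induction on the number of splits, it is enough to describe the first split of a single slope. We take its range to be $[0,\ell]$.

In the random walk case, splitting is a bijection between the crossings with dip $[a-m,a]$ and the triples made of an ascending crossing of $[0,a]$, a descending crossing of $[a-m,a]$ and an ascending crossing of $[a-m,\ell]$, all of depth less than $m$. The weight \eqref{weight} factorises over the three pieces. So these are conditionally independent with the stated laws, and $(a,m)$ has weight $Z_m(a)\check Z(m)Z_m(\ell-a+m)\,\dd a\,\dd m$. Dividing by $Z_m(\ell)$ and using $|\dd m|=m\,\dd u$ gives \eqref{theta}.

In the Brownian case we use the following classical facts; see Williams \cite{Wi} and \cite[Chapters VII and XII]{RY}.
\begin{itemize}
\item A Brownian crossing of $[0,\ell]$ is a three-dimensional Bessel process run until it hits $\ell$. Its law is unchanged if time is reversed and space is reflected.
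\item The excursions of Brownian motion below its maximum, indexed by the level $a$ of the maximum, form a Poisson process. The pairs (level, depth) have intensity $\dd a\,\dd v/v^2$.
\item Given its depth $v$, an excursion consists of a descending and an ascending Brownian crossing of height $v$, which are independent.
\end{itemize}
After it first reaches a positive level, the Bessel process is a Brownian motion conditioned to hit $\ell$ before $0$. Hence a crossing conditioned to have depth less than $m$ is obtained by restricting the intensity to $v<\min(a,m)$. This gives \eqref{rate} with $\theta=1$.

Suppose that the deepest excursion is at $(a,m)$. The excursions at lower levels form the first piece, and the descending half of the deepest excursion forms the second. The third piece is the ascending half followed by the excursions at higher levels. At height $x$ above its foot, its intensity is restricted to $v<x$ if $x<m$, and to $v<m$ if $x>m$. So the three pieces are independent and have the required laws.
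\end{proof}

\subsection{Moment estimates}

The \emph{type} of a cell $\sigma$ at scale $m$ is
\[
y_\sigma=\frac{|H(\sigma)|}{m}-1\ \ge 0 .
\]
Between splits, $\dd y/\dd u=1+y$. By Lemmas~\ref{rule} and \ref{branch}, each of the $N$ mountains splits a cell of type $y$ into cells of types $x$, $0$ and $y-x$ at rate $\theta\,\dd x$, for $0<x<y$. When $\theta=1$, the drift of $\sum_\sigma g(y_\sigma)$ is therefore $\sum_\sigma \mathcal{A}g(y_\sigma)$, where
\[
\mathcal{A}g(y)=(1+y)g'(y)+N\int_0^y\big(g(x)+g(0)+g(y-x)-g(y)\big)\,\dd x .
\]
If $g(y)=1+\kappa y$, the split of a cell increases the sum by exactly $2$, and
\begin{equation}\label{eigen}
\mathcal{A}g(y)=\kappa(1+y)+2Ny=\kappa g(y)\qquad\text{for }\kappa\in\{\lambda,1-\lambda\}.
\end{equation}
We put $g_k(y)=1+\lambda_ky$ for $0\le k\le N$.

In order to cover random walks too, we suppose that on the time interval under consideration
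\begin{equation}\label{perturb}
|\theta-1|\le\varepsilon(u)\le\tfrac12,\qquad \int\varepsilon(u)\,\dd u\le1,
\end{equation}
for a deterministic function $\varepsilon$. Types are at most $e^u$, and each slope is split at rate at most $\frac32e^u$. So on bounded time intervals the numbers of slopes and of cells have moments of all orders. This justifies taking expectations in the drift computations below.

Fix a time $u_0$ and a cell of type $y_0$ present at that time. In the next lemma, expectations are conditional on $\F_{u_0}$, and sums run over the descendants of this cell at time $u_0+u$. For non-empty $S\subset\{1,\dots,N\}$, write $\sigma\sim_S\sigma'$ if $\sigma$ and $\sigma'$ use the same slope of the $i$-th mountain for every $i\in S$. We define
\[
W_u=e^{-\lambda u}\sum_\sigma g_N(y_\sigma),\qquad
Q_S(u)=\sum_{\sigma\sim_S\sigma'}g_{N-|S|}(y_\sigma)\,g_N(y_{\sigma'}),
\]
where the pairs are ordered and may have $\sigma=\sigma'$.

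\begin{lem}\label{moments}
Under \eqref{perturb} the following hold, with constants depending only on $N$ and $q$.
\begin{enumerate}
\item[(i)] $\E\big[\sum_\sigma(1+y_\sigma)^q\big]\le C(1+y_0)^qe^{\lambda u}$ for every integer $q\ge1$.
\item[(ii)] $\E[Q_S(u)]\le C(1+y_0)^2\exp\{(\lambda+\lambda_{N-|S|})u\}$.
\item[(iii)] $W_u=g_N(y_0)+X_u+A_u$, where $X$ is a martingale, $X_0=A_0=0$, and for $v\ge u$,
\begin{align*}
\E\big[(X_v-X_u)^2\big]&\le C(1+y_0)^2e^{-(\lambda-\lambda_{N-1})u},\\
\E|A_v-A_u|&\le C(1+y_0)\int\varepsilon .
\end{align*}
\end{enumerate}
\end{lem}

\begin{proof}
(i) Since $2Ny\le\lambda g_N(y)$, identity \eqref{eigen} shows that the drift of $W$ is at most $\lambda\varepsilon W$ in absolute value. Gronwall's lemma gives the case $q=1$, and also the bound on $A$ in (iii). For $q\ge2$ a split decreases $\sum y_\sigma^q$. As $\theta\ge\frac12$, one cell contributes to the drift of this sum at most
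\[
qy^{q-1}(1+y)-\frac N2\,\frac{q-1}{q+1}\,y^{q+1}\le C .
\]
The mean number of cells is at most $C(1+y_0)e^{\lambda u}$, and (i) follows by integration.

(ii) Let $k=N-|S|$, and consider a pair $\sigma\sim_S\sigma'$ with types $y$ and $y'$. For a given split of a slope, let $\mathbf 1_\sigma$ indicate that $\sigma$ is split. The \emph{successors} of a cell are its children if it is split, and the cell itself otherwise. Cells which use different slopes have successors which use different slopes. So new terms of $Q_S$ arise only from existing ones, and there are two cases.

Suppose first that the split occurs in a mountain $i\notin S$. The contribution of the pair becomes
\[
\big(g_k(y)+2\cdot\mathbf 1_\sigma\big)\big(g_N(y')+2\cdot\mathbf 1_{\sigma'}\big).
\]
Both cells can be split only if $\sigma\sim_{S\cup\{i\}}\sigma'$, and this then happens at rate at most $\frac32y'$.

Suppose next that $i\in S$. The successors of $\sigma$ use distinct slopes of the $i$-th mountain, and their types are at most $y$. Each successor of $\sigma'$ is therefore paired with at most one of them. The contribution of the pair becomes at most
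\[
g_k(y)\big(g_N(y')+2\cdot\mathbf 1_{\sigma'}\big).
\]

Thus only $k$ mountains make the first factor grow. We now use
\[
\lambda_k(1+y)+2ky=\lambda_kg_k(y),\qquad 2ky\le\lambda g_k(y),
\]
the same relations for $g_N$, and $y'\le g_N(y')$. The drift of $Q_S$ is then at most
\[
(\lambda_k+\lambda+2\lambda\varepsilon)\,Q_S+6\sum_{i\notin S}Q_{S\cup\{i\}} .
\]
The last sum is empty when $k=0$. Since $\lambda_{k-1}<\lambda_k$ and $Q_S(0)\le g_N(y_0)^2$, Gronwall's lemma gives (ii) by induction on $k$.

(iii) A jump of $W$ equals $2e^{-\lambda u}$ times the number of cells which are split. The square of this number counts the ordered pairs of cells which are split together. So the predictable bracket of $X$ grows at rate at most $6e^{-2\lambda u}\sum_iQ_{\{i\}}(u)$. It remains to apply (ii) and to integrate.
\end{proof}

We record the consequences for Brownian crossings of $[0,1]$, where $\varepsilon=0$. Let $n_u$ be the number of cells at time $u$.

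\begin{lem}\label{mass}
In the Brownian case, almost surely, every cell $\sigma$ has a \emph{mass}
\[
W(\sigma)=\lim_{v\to\infty}e^{-\lambda v}\sum_{\sigma'\subset\sigma\text{ at time }v}g_N(y_{\sigma'})\in(0,\infty).
\]
If $\sigma$ is present at time $u$, then
\begin{equation}\label{massbounds}
\E[W(\sigma)^2\mid\F_u]\le Ce^{-2\lambda u}(1+y_\sigma)^2,\qquad
\PP\big(W(\sigma)\ge\tfrac12e^{-\lambda u}\mid\F_u\big)\ge c .
\end{equation}
The total mass $W_\infty$ has mean one. Moreover,
\begin{equation}\label{count}
\E[n_u]=\frac{(\lambda-1)e^{\lambda u}+\lambda e^{(1-\lambda)u}}{2\lambda-1},
\qquad
e^{-\lambda u}n_u\longrightarrow\frac{\lambda-1}{2\lambda-1}\,W_\infty\quad\text{in }L^2 .
\end{equation}
\end{lem}

\begin{proof}
By Lemma~\ref{moments}(iii), $W(\sigma)$ is the limit of a martingale bounded in $L^2$. Its conditional mean is $e^{-\lambda u}g_N(y_\sigma)$, and the first bound in \eqref{massbounds} holds. The second follows from the Paley--Zygmund inequality. Applying it to a descendant of $\sigma$, we get $\PP(W(\sigma)>0\mid\F_v)\ge c$ for all $v\ge u$. L\'evy's zero--one law then gives $W(\sigma)>0$.

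By \eqref{eigen}, $W_u'=e^{(\lambda-1)u}\sum_\sigma(1+(1-\lambda)y_\sigma)$ is also a martingale with mean one, and
\[
(2\lambda-1)\,e^{-\lambda u}n_u=(\lambda-1)W_u+\lambda e^{-(2\lambda-1)u}W_u' .
\]
This gives the mean of $n_u$. As before, the bracket of $W'$ grows at rate at most $6e^{2(\lambda-1)u}\sum_iQ_{\{i\}}(u)$. So the last term has second moment at most $Ce^{-(\lambda-\lambda_{N-1})u}$, which completes the proof.
\end{proof}

\section{Proofs}

\subsection{Random walk mountains}

The proof of Theorem~\ref{thm:walk} relies on the following estimates. It is important that they are uniform in the height of the slope.

\begin{lem}\label{renewal}
Under Assumption~\ref{steps}, $Z$ is bounded, and there is $m_1$ such that the following hold for $m\ge m_1$.
\begin{enumerate}
\item[(i)] $Z_m(x)>0$ for $x\ge m$, and the factor \eqref{theta} satisfies $|\theta-1|\le Cm^{-1/2}$.
\item[(ii)] For a mountain of any height $\ell\ge m$, conditioned to have depth less than $m$, the mean number of interior vertices with altitude in an interval $H$ is at most $C_m|H|$, where $C_m$ depends only on $m$ and $p$.
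\end{enumerate}
\end{lem}

\begin{proof}
Let $(S_j)$ be the unconditioned walk. All densities below are the versions obtained by integrating products of $p$. Let $\nu$ be the density of the first ascending ladder height, and let $\mu$ be its mean. Let $\nu_w$ be the part of $\nu$ coming from paths whose intermediate vertices lie in $(-w,0)$.

\emph{Step 1: overshoots.} From any starting point in $(-\infty,0]$, the mean number of visits to $[-j-1,-j]$ before entering $(0,\infty)$ is at most $C(1+j)$. This follows by cutting the path at its maximum, which expresses the Green measure through the renewal measures of the two ladder processes \cite[Chapter XII]{Fe}. Hence the overshoot above any level, from any point below it, has density at most $Ce^{-cx}$. The same holds downwards. By optional stopping, the walk started at $0$ falls below $-w$ before exceeding $v\ge0$ with probability at most $(v+C)/w$. The strong Markov property now gives
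\begin{equation}\label{ladder}
\nu(x)\le Ce^{-cx},\qquad 0\le\nu(x)-\nu_w(x)\le\frac{C}{1+w}\,e^{-cx}.
\end{equation}
For a density with such an exponential bound, the renewal density $r=\sum_{j\ge1}\nu^{*j}$ is bounded and satisfies $r(x)=1/\mu+O(e^{-cx})$; see \cite[Section VII.2]{As}. In particular, $Z\le r$ is bounded.

\emph{Step 2: the function $Z$.} Let $T$ be the first passage time above $x-\sqrt x$, and let $E$ be the event that $S_1,\dots,S_T$ are positive. Then $\PP(E)\le C/x$. We apply optional stopping at the exit from $(0,x-\sqrt x\,]$. On $E^c$, the exit position is the first descending ladder point. By Step 1, this gives
\[
\E[S_T;E]=\check\mu+O(\PP(E)).
\]
The overshoot at $T$ has an exponential tail, so also $\E[S_T;E]=x\PP(E)+O(x^{-1/2})$. Therefore $x\PP(E)=\check\mu+O(x^{-1/2})$.

Now $Z(x)$ is the density of a ladder point at $x$ reached before the walk enters $(-\infty,0]$. The paths with $S_T>x-\sqrt x/2$ contribute $O(e^{-c\sqrt x})$. On the rest of $E$, the conditional density is $r(x-S_T)$, less the contribution of the paths which first enter $(-\infty,0]$. The latter is at most $Cx^{-1/2}\sup r$. We conclude that
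\begin{equation}\label{Zasym}
Z(x)=\frac{\check\mu}{\mu x}\big(1+O(x^{-1/2})\big).
\end{equation}

\emph{Step 3: the function $Z_m$.} Cutting a crossing at its highest interior vertex, we get
\begin{equation}\label{Zeq}
Z_m(x)=p(x)+\int_0^xZ_m(w)\,\nu_{\min(w,m)}(x-w)\,\dd w .
\end{equation}
By \eqref{ladder}, for large $m$ there is $\kappa=O(1/m)$, $\kappa\ge0$, such that $\tilde\nu(x)=e^{\kappa x}\nu_m(x)$ is a probability density. These densities are bounded uniformly in $m$. Hence their renewal measures give uniformly bounded mass to unit intervals.

Put $Y(x)=Z(m)e^{-\kappa(x-m)}$. On $[m,\infty)$, both $Z_m$ and $Y$ solve an equation of the form
\[
F(x)=\phi(x)+\int_m^xF(w)\,\nu_m(x-w)\,\dd w,
\]
with respective source terms
\[
\phi_1(x)=p(x)+\int_0^mZ(w)\,\nu_w(x-w)\,\dd w,\qquad
\phi_2(x)=\int_{-\infty}^mY(w)\,\nu_m(x-w)\,\dd w .
\]
For $m-\sqrt m\le w\le m$, estimate \eqref{Zasym} gives $Z(w)=O(1/m)$ and $Z(w)-Y(w)=O(m^{-3/2})$. The term $p(x)$ and the range $w<m-\sqrt m$ contribute $O(e^{-c\sqrt m}e^{-c(x-m)})$. Using \eqref{ladder}, we obtain
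\[
|\phi_1(x)-\phi_2(x)|\le Cm^{-3/2}e^{-c(x-m)} .
\]
After multiplication by $e^{\kappa(x-m)}$, the equation for $Z_m-Y$ is a renewal equation for $\tilde\nu$. It follows that $|Z_m(x)-Y(x)|\le Cm^{-3/2}e^{-\kappa(x-m)}$, that is,
\begin{equation}\label{Zm}
Z_m(x)=Z(m)\,e^{-\kappa(x-m)}\big(1+O(m^{-1/2})\big),\qquad\text{uniformly in }x\ge m .
\end{equation}
The exponentials cancel in \eqref{theta}, and $m^2Z(m)\check Z(m)=1+O(m^{-1/2})$ by \eqref{Zasym}. This proves (i).

\emph{Step 4: the number of vertices.} For $x>0$, let $G(x)$ be the total weight of the paths from $0$ to $x$ which never fall by $m$ or more below their running maximum. Those which end at their maximum have weight
\[
\sum_{j\ge1}\nu_m^{*j}(x)=e^{-\kappa x}\sum_{j\ge1}\tilde\nu^{*j}(x)\le Ce^{-\kappa x}.
\]
After its maximum a path stays in an interval of length $m$, from which the mean exit time is finite. So $G(x)\le C_me^{-\kappa x}$. The mean density of interior vertices at altitude $x$ is at most $G(x)G(\ell-x)/Z_m(\ell)$. By \eqref{Zm} this is at most $C_m$, and (ii) follows.
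\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:walk}]
(i) Let $m_0$ be a large constant and $u_*=\log(L/m_0)$. We apply Lemma~\ref{renewal}(i) to $p$ and to $\check p$. It shows that \eqref{perturb} holds on $[0,u_*]$, with
\[
\varepsilon(u)=C(Le^{-u})^{-1/2},\qquad\int_0^{u_*}\varepsilon(u)\,\dd u\le Cm_0^{-1/2}.
\]

We start with the upper bound. Let $\sigma$ be a cell at scale $m_0$, and let $V_i$ be the number of interior vertices of its $i$-th slope with altitude in $H(\sigma)$. By Lemmas~\ref{rule} and \ref{route}, $\sigma$ contains at most $\prod_i(1+V_i)$ moves. The $V_i$ are independent given $\F_{u_*}$. Lemmas~\ref{renewal}(ii) and \ref{moments}(i) therefore give
\[
\E[\NN_L]\le C\,\E\Big[\sum_{\sigma\text{ at scale }m_0}(1+y_\sigma)^N\Big]\le CL^\lambda .
\]

For the lower bound, fix $\eta>0$. By Lemma~\ref{mass} there is $w>0$ such that, in the Brownian case, $\PP(W_u>2w)\ge1-\eta$ for all large $u$. By Lemma~\ref{moments}(iii), we may choose such a $u$, and then $m_0$, so that for the walks
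\[
\PP(|W_{u_*}-W_u|>w)\le\eta\qquad\text{for all large }L .
\]
Divide the altitudes of the walks by $L$. Up to the fixed time $u$, the rates \eqref{rate} for the walks and for Brownian crossings of $[0,1]$ differ by a factor $1+O(L^{-1/2})$. Couple the two splitting processes so that they jump together at the smaller of the two rates. They separate before time $u$ with probability $O(L^{-1/2})$, since the mean number of Brownian splits by that time is finite. Hence $\PP(W_{u_*}>w)\ge1-3\eta$ for large $L$.

By Lemma~\ref{moments}(i), at time $u_*$ we have $\sum_\sigma g_N(y_\sigma)^2\le C\eta^{-1}e^{\lambda u_*}$ with probability at least $1-\eta$. When both events occur, the Cauchy--Schwarz inequality gives
\[
\NN_L\ \ge\ \frac{\big(\sum_\sigma g_N(y_\sigma)\big)^2}{\sum_\sigma g_N(y_\sigma)^2}\ \ge\ c\,\eta\, w^2\Big(\frac{L}{m_0}\Big)^{\lambda}.
\]
This holds with probability at least $1-4\eta$. Together with the upper bound and Markov's inequality, it proves (i).

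(ii) For Laplace steps, overshoots are exponential with mean one. Optional stopping gives $\nu_w(x)=\frac{w+1}{w+2}\,e^{-x}$. Equation \eqref{Zeq} then becomes
\[
Z_m'(x)=-\frac{Z_m(x)}{\min(x,m)+2},\qquad Z_m(0)=\frac12 .
\]
Thus $Z_m(x)=(m+2)^{-1}e^{-(x-m)/(m+2)}$ for $x\ge m$. By Lemma~\ref{branch}, dips $[a-m,a]$ appear with intensity $\dd a\,\dd m/(m+2)^2$.

Now raise by $2$ the upper endpoint of the range of every slope, every cell and every dip. The scale $m$ becomes $m+2$, the intensity becomes the Brownian one, and the comparisons in Lemma~\ref{rule} are unaffected. By scaling, $\NN_L$ has the law of the Brownian count $n_u$ with $e^u=(L+2)/2$. The result follows from \eqref{count}, and the limit variable is $W_\infty$.
\end{proof}

\subsection{Brownian mountains}

We need two more lemmas. The first converts scales of altitude into scales of time. The second reduces general continua to routes.

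\begin{lem}\label{sizes}
Let $\delta\in(0,1)$. Almost surely, for all large integers $k$, every slope of a Brownian crossing at scale $m=e^{-k}$ has duration between $m^{2+\delta}$ and $m^{2-\delta}$, and height at most $m^{1-\delta}$.
\end{lem}

\begin{proof}
The crossing is a piece of a Brownian path on some interval $[0,T]$, with $T$ an integer. Divide time into intervals of length $m^2$. On a slope, the increments over these intervals are either all greater than $-m$ or all less than $m$. For fixed $T$, the probability that this happens for some $m^{-\delta}-2$ consecutive intervals is at most $CTm^{-2}\exp(-cm^{-\delta})$. The Borel--Cantelli lemma gives the upper bound on the duration. The other two bounds follow from H\"older continuity of every order less than $1/2$, since slopes have height at least $m$.
\end{proof}

Call a box \emph{rational} if its $i$-th side is a piece of $B_i$ for each $i$, and its range has rational endpoints. There are countably many such boxes.

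\begin{lem}\label{cover}
Almost surely, the union of all the continua in $M$ is covered by the routes of the rational boxes, together with a countable set.
\end{lem}

\begin{proof}
We may assume that the paths are generic and nowhere monotone, and that their local extrema in $(0,\infty)$ have irrational values. We use the boundary bumping theorem \cite[Chapter V]{Na}: each component of a proper closed subset of a continuum meets the boundary of that subset. In particular, every point of a continuum lies in arbitrarily small subcontinua.

Let $\bt$ belong to a continuum $K\subset M$, which we may take to be small. The interval $h(K)$ is non-degenerate, because no $B_i$ is constant on an interval. Choose a rational $c\neq h(\bt)$ in its interior. By symmetry, we suppose that $c>h(\bt)$. The component $K'$ of $\bt$ in $K\cap\{h\le c\}$ meets $\{h=c\}$. Put $b_1=\min_{K'}h$.

Let $J_i$ be the largest interval which contains the $i$-th projection of $K'$ and on which $b_1\le B_i\le c$. If $K$ is small, $J_i$ is a compact subset of $(0,\infty)$. Both $b_1$ and $c$ are attained on $J_i$, and $c$ is attained only at endpoints. At each endpoint, $B_i$ equals $b_1$ or $c$.

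Suppose first that every $J_i$ has an endpoint at altitude $b_1$. By maximality, $B_i$ goes below $b_1$ immediately beyond this endpoint. So for a rational $b<b_1$ close to $b_1$, every $J_i$ lies in a crossing of $[b,c]$. Then $K'$ lies in a rational box and contains its summit. By Lemma~\ref{route}, $\bt$ is on the route of this box.

Otherwise some $J_i$ has both endpoints at altitude $c$. It then consists of two crossings of $[b_1,c]$, which meet at a local minimum. By genericity, every other $J_j$ is a single crossing of $[b_1,c]$. Thus $K'\subset M(C^-)\cup M(C^+)$ for two boxes $C^\pm$, and these two sets meet only at their common foot, which belongs to $K'$. Only countably many points can be such a foot.

If $\bt$ is not this foot, Lemma~\ref{route} applied to the connected sets $K'\cap M(C^\pm)$ shows that $\bt$ lies on $\Gamma(C^+)$, say. The subarc from the summit to $\bt$ stays above some rational level $b>b_1$. It therefore lies in a rational box over $[b,c]$ and contains its summit. Another application of Lemma~\ref{route} ends the proof.
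\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bm}]
(i) We write $m=e^{-k}$, with $k$ an integer. By \eqref{massbounds} and Lemma~\ref{moments}(i),
\begin{equation}\label{squares}
\E\Big[\sum_{\sigma\text{ at scale }m}W(\sigma)^2\Big]\le Cm^{\lambda}.
\end{equation}
The masses are positive and additive, and by \eqref{squares} the largest mass at scale $m$ tends to zero. We repeat the parametrisation in the proof of Lemma~\ref{route}, now giving each cell $\sigma$ an interval of length $W(\sigma)$. This defines a homeomorphism $\gamma:[0,W_\infty]\to\Gamma(C)$.

We first show that no cell is too light. Fix $\eta>0$, and let $k'=\lceil(1+\eta)k\rceil$ and $m'=e^{-k'}$. Let $E_k\in\F_{k'}$ be the event that all slopes at scale $m'$ have height at most $m^{1+\eta/2}$. By Lemma~\ref{sizes}, $E_k$ occurs for all large $k$.

The ranges of the descendants at scale $m'$ of a cell $\sigma$ at scale $m$ cover $H(\sigma)$, and $|H(\sigma)|\ge m$. Choose at least $\frac12m^{-\eta/2}$ points of $H(\sigma)$ with spacing $2m^{1+\eta/2}$. For each point, choose a descendant whose range contains it. On $E_k$ no two of these descendants use a common slope, so their masses are independent given $\F_{k'}$, by Lemma~\ref{branch}. From \eqref{massbounds} we get
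\[
\PP\big(E_k,\ W(\sigma)<\tfrac12(m')^{\lambda}\text{ for some }\sigma\text{ at scale }m\big)
\le\E[n_k]\,(1-c)^{m^{-\eta/2}/2}.
\]
The right-hand side is summable in $k$, and $\eta$ is arbitrary. Thus for every $\delta>0$, all cells at scale $m$ have mass greater than $m^{\lambda+\delta}$ when $k$ is large.

Two parameters at distance at most $m^{\lambda+\delta}$ then belong to the intervals of equal or adjacent cells. By Lemma~\ref{sizes}, their images differ by at most $2m^{2-\delta}$ in each coordinate. So $\gamma$ is H\"older continuous of every order less than $2/\lambda=1/d_N$. In particular, the upper Minkowski dimension of the route is at most $d_N$.

We turn to the lower bound. Call a cell at scale $m$ \emph{heavy} if its mass exceeds $m^{\lambda-\delta}$. By \eqref{squares}, the heavy cells have mean total mass at most $Cm^\delta$, which is summable in $k$. So almost surely, Lebesgue-almost every parameter belongs to the interval of a heavy cell for only finitely many $k$. Given a non-degenerate interval $J\subset[0,W_\infty]$, we can therefore find $k_0$ and a Borel set $J'\subset J$ of positive measure which avoids these intervals for all $k\ge k_0$.

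By Lemma~\ref{sizes}, for large $k$ a cube of side $m^{2+\delta}$ meets at most $3^N$ products of slopes. By Lemma~\ref{rule}, it meets at most $3^N$ cells. The image under $\gamma$ of Lebesgue measure on $J'$ thus gives it mass at most $3^Nm^{\lambda-\delta}$. The mass distribution principle yields
\[
\dim_H\gamma(J)\ge\frac{\lambda-\delta}{2+\delta}.
\]
Letting $\delta\downarrow0$, we obtain the dimension of every subarc. Finally, the image of any ascent is the route, so no ascent is H\"older continuous of an order greater than $1/d_N$.

(ii) Enumerate in order of time the crossings of a rational interval by each $B_i$. By the strong Markov property and the reversal symmetry recalled in the proof of Lemma~\ref{branch}, each of them, read from foot to summit, is a Brownian crossing. So by scaling, part (i) applies simultaneously to all rational boxes. Their routes provide continua in $M$. By Lemma~\ref{cover} and countable stability, the union of all the continua in $M$ has packing dimension at most $d_N$.

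Let $K\subset M$ be a continuum. It is covered by countably many routes and points. By Baire's theorem, one of these routes contains a non-empty relatively open subset of $K$, and hence a subcontinuum of $K$. This subcontinuum is a subarc of the route, so $\dim_HK\ge d_N$. This completes the proof.
\end{proof}

\end{document}
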